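\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{de}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{Remarks}[prop]{Remarks}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}_2}
\def\A{{\mathbb A}}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Infinite order corks from every nontrivial knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Attaching an $m$--framed 2--handle to the meridian of a thickened knot exterior gives a contractible 4--manifold with an incompressible torus in its boundary. For every nontrivial knot and every $m\ne0$, we determine which twists on this torus extend smoothly over the 4--manifold. This answers both parts of a question of Gompf. The longitudinal twist gives an infinite order cork unless $|m|=1$ and the knot is a torus knot. When $|m|\ge2$, every nontorus knot gives a $(\Z\oplus\Z)$--cork. The obstruction is an invariant of surfaces in the contractible manifold, built from Khovanov homology, whose values are sums of isotopy classes of incompressible surfaces in the knot exterior.
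\end{abstract}
\maketitle

\section{Introduction}

Every diffeomorphism of the boundary of a compact, contractible 4--manifold extends to a homeomorphism \cite{F}. Akbulut \cite{A} found one that does not extend smoothly, and regluing by such maps accounts for all exotic smoothings of closed, simply connected 4--manifolds \cite{CFHS}, \cite{Ma}. Gompf \cite{G1} found the first examples for which no nonzero power extends. They belong to a family indexed by a knot and an integer, but his proof, an embedding into an elliptic surface, is special to certain double twist knots. He asked what happens in the rest of the family. We give the complete answer, without using gauge theory or Floer homology.

\begin{de}[\cite{AKMR}]
A {\em $G$--cork} is a smooth, compact, contractible 4--manifold $C$ with an action of the group $G$ on $\partial C$, such that no nontrivial element extends to a diffeomorphism of $C$.
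\end{de}

Let $P$ be the exterior of a knot $\kappa\subset S^3$, with boundary torus $T$, meridian $\mu$ and longitude $\lambda$, and let $I=[-1,1]$. Gompf's contractible manifold $C(\kappa,m)$ is $P\times I$ with a 2--handle attached along $\mu\times\{0\}$, with framing $m$ relative to $T$. A diffeomorphism $g$ of $P$ that is the identity near $T$ determines a diffeomorphism $\hat g$ of $\partial C(\kappa,m)$, equal to $g$ on $P\times\{-1\}$ and to the identity elsewhere. For $t\in H_1(T)$, let $g_t$ be the twist that translates the parallel tori in a collar of $T$ once around the loop $t$. The {\em torus twists} $f_t=\hat g_t$ form an action of $H_1(T)\cong\Z\oplus\Z$. Those that extend smoothly over $C(\kappa,m)$ form a subgroup $\E(\kappa,m)$.

\begin{thm}\label{main}
For every nontrivial knot $\kappa$ and every $m\neq0$, the subgroup $\E(\kappa,m)\subset H_1(T)$ is as follows:
\[
\begin{array}{l|cc}
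 & |m|=1 & |m|\ge2\\ \hline
\kappa\text{ is the $(p,q)$ torus knot} & H_1(T) & \Z(pq\mu+\lambda)\\
\kappa\text{ is not a torus knot} & \Z\mu & 0
\end{array}
\]
\end{thm}

\noindent The twists listed were already known to extend. Gompf \cite[Corollary~4.2]{G2} extended $f_\mu$ when $|m|=1$. Ray and Ruberman \cite{RR} treated torus knots with $|m|=1$. For a torus knot, the circle action on $P$ gives an isotopy rel boundary from $g_{pq\mu+\lambda}$ to the identity, so that twist extends for every $m$. What we prove is that no other twist extends.

\begin{cor}\label{answer}
Let $\kappa$ be nontrivial and $m\ne0$.
\begin{itemize}
\item[(a)] $(C(\kappa,m),f_\lambda)$ is a $\Z$--cork unless $\kappa$ is a torus knot and $|m|=1$.
\item[(b)] $(C(\kappa,m),f_\mu)$ is a $\Z$--cork if and only if $|m|\ge2$.
\item[(c)] The torus twists make $C(\kappa,m)$ a $(\Z\oplus\Z)$--cork if and only if $|m|\ge2$ and $\kappa$ is not a torus knot.
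\end{itemize}
\end{cor}

\begin{proof}
Intersect $\E(\kappa,m)$ with $\Z\lambda$, $\Z\mu$ and $H_1(T)$.
\end{proof}

This settles \cite[Question~1.6]{G1}. Part (a) was proved in \cite{G1} for the double twist knots $\kappa(r,-s)$ with $r,s>0$. The closest later work is that of Dai, Mallick and Zemke \cite{DMZ}. Under a condition on the knot Floer complex of $\kappa$, they showed that $f_{i\lambda+j\mu}$ extends over no homology ball when $i$ and $m$ are odd. Their method does not treat even powers, and it gave no example of a nonextending meridian twist. In another direction, Teng \cite{Te} showed that Gompf's simplest cork is Stein; see also \cite{AAPY}.

Theorem~\ref{main} comes from a rigidity property of the manifolds $C(\kappa,m)$. Although the 2--handle kills the fundamental group, the smooth structure still distinguishes the essential surfaces of $P$. This property is not special to knots in $S^3$.

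\begin{thm}\label{rigid}
Let $P$ be a compact, connected, orientable, irreducible 3--manifold whose boundary is an incompressible torus $T$. Let $C$ be obtained from $P\times I$ by attaching a 2--handle along an essential circle $\mu\subset T\times\{0\}$ with framing $m\ne0$. Let $F\subset P$ be a connected essential surface with nonempty boundary.
\begin{itemize}
\item[(a)] If $F'$ is essential, $\partial F'=\partial F$, and $F\times\{1\}$ and $F'\times\{1\}$ are smoothly isotopic in $C$ rel boundary, then $F$ and $F'$ are isotopic in $P$ rel boundary.
\item[(b)] Suppose that $|m|\ge2$, or that $F$ has boundary slope $\mu$. If $\hat g$ extends smoothly over $C$, then $g(F)$ is isotopic to $F$ in $P$ rel boundary.
\end{itemize}
\end{thm}

Here is the idea of (b). The top copy of $F$ can be moved to the bottom by banding it to cocores of the handle, one for each place where $\partial F$ crosses $\mu$. An extension of $\hat g$ replaces these cocores by unknown disks, which turn the top copy of $F$ into the bottom copy of $g(F)$. The same disks can be banded on in a second way that returns $F$ to the top. For $|m|\ge2$, our invariant takes the same value on both bandings, whatever the disks are. For $|m|=1$ this fails, and we compare two surfaces with different slopes instead.

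The invariant combines several known ideas. Bar-Natan's cobordism theory \cite{BN} gives skein modules of 3--manifolds, which Asaeda and Frohman \cite{AF} and Kaiser \cite{K} related to incompressible surfaces. It also gives homology theories for links in thickened surfaces \cite{APS}, \cite{QW}. We treat the 2--handle as in the cabling formula of Manolescu and Neithalath \cite{MN} for the skein lasagna modules of \cite{MWW}. Like \cite{MN} and Ren and Willis \cite{RW}, we use the extreme homological degree of a full twist, whose structure goes back to Rozansky \cite{Ro}. Khovanov homology was first used to distinguish compact, orientable exotic 4--manifolds in \cite{RW}, and was applied to Mazur manifolds by Nahm \cite{N}.

Section~\ref{Spin} finds the essential surfaces we need, using Culler--Shalen theory. Sections~\ref{Project} and~\ref{Handle} construct the invariant, and Section~\ref{Obstruct} proves the theorems.

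\section{Spinning essential surfaces}\label{Spin}

A properly embedded surface in $P$ is {\em essential} if each component is orientable and incompressible, and is not a sphere, a disk or a boundary parallel annulus. Since $T$ is a torus, essential surfaces are boundary incompressible. In particular, suppose a disk meets $F\cup T$ exactly in its boundary, which consists of an arc in $F$ and a spanning arc of an annulus of $T$ cut along $\partial F$. Then $F$ is not essential: it is one-sided if $\partial F$ is connected, and otherwise it is compressible or has a boundary parallel annulus component.

In this section $P$ is the exterior of a nontrivial knot $\kappa$. A connected essential surface with nonempty boundary is {\em strict} if it is not a fiber of a fibration $P\to S^1$.

\begin{lem}\label{spin}
If $F$ is strict with slope $\sigma$, and $g_t(F)$ is isotopic to $F$ rel boundary, then $t\in\Z\sigma$.
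\end{lem}

\begin{proof}
The twist $g_t$ is isotopic to the identity by an isotopy that translates $T$ around $t$. Combining this with the given isotopy, we obtain a diffeomorphism of $(P,F)$ with a lift to the universal cover that commutes with $\pi_1(P)$ and acts on a boundary plane as $t^{\pm1}$. This lift acts on the Bass--Serre tree of $F$. The lifts of $\partial F$ in the plane are parallel lines. Consecutive lines lie in different lifts of $F$, since $F$ is essential, so they determine a line $\ell$ in the tree.

If $t\notin\Z\sigma$, our lift translates $\ell$ nontrivially. Then $\ell$ is its axis, so $\pi_1(P)$ preserves $\ell$. Since $\pi_1(P)$ is transitive on edges, $\ell$ is the whole tree. Thus $\pi_1(F)$ is normal, with quotient $\Z$ or $\Z/2*\Z/2$. The second case is excluded by $H_1(P)=\Z$, and in the first $F$ is a fiber by Stallings' theorem.
\end{proof}

\begin{lem}\label{slopes}
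The $(p,q)$ torus knot has a strict surface of slope $pq\mu+\lambda$. Every other nontrivial knot has strict surfaces $F$ and $F'$ with different slopes. If $\kappa$ is composite, $F$ can be chosen with slope $\mu$. If $\kappa$ is prime, $F$ can be chosen so that every union of disjoint, nonperipheral incompressible tori can be isotoped off it.
\end{lem}

\begin{proof}
A surface whose slope is not $\lambda$ is not a fiber. For a torus knot we can therefore use the cabling annulus. For other knots we induct on the number of JSJ pieces. The piece $P_0$ containing $T$ is a composing space if $\kappa$ is composite, and otherwise is hyperbolic or a cable space. We will choose $F\subset P_0$, which gives the last assertion.

Suppose $P_0$ is hyperbolic. Thurston's deformation theory \cite{NZ} gives a curve of $\mathrm{SL}_2(\mathbb C)$ characters through the complete structure along which the cusps other than $T$ have constant traces, while every nontrivial element of $\pi_1(T)$ has nonconstant trace. Given any slope $\sigma_0$, choose an ideal point at which its trace has a pole. By \cite[Theorem~2.2.1 and Proposition~2.3.1]{CS}, $\pi_1(P_0)$ acts on a tree so that an element fixes a vertex exactly when its trace is finite there, and the action has a dual essential surface missing the other cusps. Since $\sigma_0$ fixes no vertex, some component meets $T$ with a slope $\sigma_1\ne\sigma_0$. This component is essential in $P$. It is not a fiber: if $P_0\neq P$ it misses an incompressible torus, and if $P_0=P$ a normal subgroup fixing a vertex must have central image under the irreducible representations on the curve \cite[Proposition~1.2.7]{CGLS}. Repeating the argument with $\sigma_1$ in place of $\sigma_0$ gives the second surface.

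Suppose $P_0$ is Seifert fibered. Let $F$ be a cabling or decomposing annulus, whose slope is that of the Seifert fibers. Each inner boundary torus of $P_0$ bounds a knot exterior, and the fiber slope is not an integral slope of that knot. By induction, each of these exteriors contains a strict surface whose slope differs from the fiber slope. There is a horizontal surface in $P_0$ with these inner slopes. Take parallel copies so that the boundaries match, and double the union to make it orientable. The result is essential, since it is glued from essential pieces along incompressible tori. Let $F'$ be a component meeting $T$. Its slope differs from that of $F$. It is not a fiber, since a fiber would meet the inner exteriors in fibers.
\end{proof}

\section{Projecting surfaces to the 3--manifold}\label{Project}

Now let $P$ be as in Theorem~\ref{rigid}. All coefficients will be in $\F$.

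For a closed 1--manifold $\gamma\subset T$, the {\em skein module} $\B(\gamma)$ is spanned by isotopy classes rel boundary of compact surfaces in $P$ bounded by $\gamma$. These may be nonorientable and may carry dots. The relations are:
\begin{itemize}
\item a sphere bounding a ball equals 1 if it has one dot and 0 if it has none;
\item a surface with two dots on one component equals 0;
\item (neck cutting) a surface equals the sum of the two surfaces obtained by surgering it along a disk and dotting one of the two new disks.
\end{itemize}
The degree of a surface is its Euler characteristic minus twice its number of dots. The same relations define a category of cobordisms between 1--manifolds in any oriented surface $\Sigma$. In it, a circle bounding a disk can be replaced by a factor $V=\F\oplus\F$, spanned by the undotted and dotted disks.

A link or tangle diagram on $\Sigma$ has a complex in this category, formed from its resolutions \cite{BN}. We place the two smoothings of a crossing in homological degrees $-\frac12$ and $\frac12$, and shift their quantum degrees by the same amounts. A dotted cobordism between links in $\Sigma\times I$ induces a homogeneous chain map, and the second and third Reidemeister moves preserve both gradings. Up to homotopy, the map depends only on the isotopy class of the cobordism rel boundary, and it respects the relations above \cite[Theorem~4 and Section~11]{BN}; see also \cite{QW}. The proof checks moves in a disk. Mod 2, orientations affect the maps only through an overall grading shift, so the result holds for any $\Sigma$ and for unoriented links and cobordisms.

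For a diagram $D$ on $T$, applying $\B$ to the resolutions gives a complex $\B(D)$, with homology $H\B(D)$. Call a surface in $P\times I$ {\em flat} if it projects to an embedded surface in $P$.

\begin{prop}\label{class}
A dotted surface $S\subset P\times I$, bounded by a link in $T\times I$ with diagram $D$, determines a class $[S]\in H\B(D)$. The class is invariant under isotopy rel boundary, respects the skein relations, and is natural under attaching link cobordisms along $T\times I$. If $S$ is flat, $[S]$ is its projection.
\end{prop}

\begin{proof}
Fix a Morse function on $P$ that is the collar coordinate near $T$ and is maximal there. A generic $S$ misses the arcs $\{z\}\times I$ over the critical points $z$. Slicing $S$ gives a movie of link diagrams on the level surfaces, from the empty diagram to $D$. Near a critical level the diagram only moves by an isotopy, away from the critical point. Each event in the movie gives a matrix of cobordisms embedded between two levels in $P$. The product of these matrices is a cycle $(S_s)$, with one entry $S_s\in\B(D_s)$ for each resolution $D_s$. Let $[S]$ be its class.

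A generic isotopy is a composite of isotopies with small support. One that avoids the critical arcs takes place over a product region between two levels, so it changes the corresponding chain map by a homotopy. One that crosses a critical arc can be supported over a small ball about $z$, over which $S$ is a single flat disk. Before and after it, every term of the cycle meets the ball in the projection of that disk, and the terms agree outside the ball. Thus the cycle is unchanged. The other assertions follow from the construction and the corresponding properties of link cobordisms.
\end{proof}

From now on, $\gamma$ is the nonempty boundary of an essential surface. Let $E$ be the vector space with basis the isotopy classes rel boundary of essential surfaces bounded by $\gamma$. Closed components are allowed.

\begin{lem}\label{essential}
There is a linear map $e\colon\B(\gamma)\to E$ given as follows. If each component of a surface is either a sphere with one dot or an undotted essential surface, $e$ deletes the spheres. On all other surfaces, $e$ is zero.
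\end{lem}

\begin{proof}
Only neck cutting needs checking. Suppose the boundary of the surgery disk is essential in the surface. The original surface then has value 0. If the curve is nonseparating, the two new terms are equal and cancel. If it is separating, each term has a dot on a component that is not a sphere.

If the curve is inessential, the surgery splits off a sphere. At most one term gives this sphere exactly one dot, and that term leaves the original number of dots on the remainder. (If neither term does, the original component had at least two dots.) The sphere bounds a ball, which contains no essential component. Hence the nonspherical components are all essential before the surgery if and only if they are afterward. In that case they change by an isotopy across the ball.
\end{proof}

Fix an annular neighborhood $\A$ of $\mu$ in $T$. Arrange that $\gamma$ meets $\mu$ minimally, in $N$ points, and meets $\A$ in a system $r$ of $N$ evenly spaced radial arcs, the {\em strands}. Our diagrams will agree with $\gamma$ outside $\A$, and we denote them by their parts in $\A$. Assume $N>0$ for the rest of this section.

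Call a crossingless tangle $a\subset\A$ {\em straight} if its arcs are isotopic to $r$ rel endpoints. Its circles then bound disks. If there are $c$ of them, set $W(a)=V^{\otimes c}$, so that $\B(a)=\B(\gamma)\otimes W(a)$. If $a$ is not straight, set $W(a)=0$. In both cases we obtain a surjection
\[
e\colon\B(a)\to E\otimes W(a).
\]

\begin{lem}\label{local}
$W$ extends to a graded functor on cobordisms between tangles in $\A$, depending only on $N$, for which these surjections are natural.
\end{lem}

\begin{proof}
Consider an elementary cobordism from $a$ to $b$. There is nothing to check unless $b$ is straight. If $a$ is also straight, the cobordism is an isotopy, a dot, or a Morse move involving a trivial circle. Neck cutting expresses its effect by the usual maps between tensor powers of $V$, plus terms with a dot on a strand. The map $e$ kills the latter.

If $a$ is not straight, the cobordism is a saddle whose dual arc spans one of the rectangles of $\A$ cut along the arcs of $b$. After the circles of $b$ are capped off, this arc lies on a boundary compressing disk of the kind described in Section~\ref{Spin}. Thus $e$ vanishes on the image of the saddle.

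The resulting maps on $W$ satisfy all relations between cobordisms, since $e$ is onto and $E\ne0$.
\end{proof}

We therefore have complexes $W(D)$ and natural maps $e\colon H\B(D)\to E\otimes HW(D)$.

\begin{lem}\label{row}
Let $D$ consist of $r$ and a family of disjoint circles in $\A$, with each strand lying over all the circles or under all of them. Then $HW(D)$ is concentrated in homological degree 0. If all the circles are essential, it is also concentrated in quantum degree 0.
\end{lem}

\begin{proof}
By a regular isotopy, move the trivial circles away from $r$ and make each essential circle cross each strand once. In a straight resolution, all crossings on a given essential circle must turn the strands in the same direction, since otherwise some strand turns back. The two directions must also occur equally often. They contribute opposite amounts to each grading.
\end{proof}

\section{Passing over the handle}\label{Handle}

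Orient $P$ so that the framed attaching circle has a diagram in $\A$ with blackboard framing and $|m|$ positive curls. A {\em lift} of $\gamma$ is a link in $T\times I$ projecting to $\gamma$, with each strand passing over or under the attaching solid torus. Fix a lift. For even $k$, let $D_k$ be the diagram of its union with $k$ parallel copies of the framed attaching circle. Let $D_k^x$ be obtained by adding a meridian $x$ of the attaching solid torus, disjoint from $r$ in the diagram.

Slide the curls into a box that misses $r$ and contains $x$, if $x$ is present. Let $Y_k$ be the complex of the $(k,k)$--tangle in the box. Set $\epsilon=1$ if $x$ is present and $\epsilon=0$ if not. {\em Whenever $\epsilon=1$ in this section, we assume $|m|\ge2$.}

We write composition of tangles by juxtaposition, and write $M^\vee$ for the reflection of $M$. The {\em through-degree} of a crossingless tangle is the number of its arcs that join the two ends of the box. If $M$ is a crossingless $(k,j)$--tangle, sliding it through the box is a regular isotopy. This gives an equivalence
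\begin{equation}\label{slide}
Y_kM\simeq MY_j,
\end{equation}
which is natural up to homotopy under cobordisms of $M$.

\begin{lem}\label{top}
$Y_k$ is homotopy equivalent to a complex that vanishes in positive degrees, and whose terms in degrees $0$ and $-1$ have through-degree $0$.
\end{lem}

\begin{proof}
Remove closed circles and cancel isomorphisms in the differential, so that every remaining entry is a combination of cobordisms of degree less than that of an identity. Given $j_0$, choose a term $K$ of maximal homological degree $i$ among those with through-degree at least $j_0$. Let $j$ be its through-degree, which is even.

Work modulo the morphisms that factor through tangles of through-degree less than $j$. This ideal is closed under composition with tangles. All terms of degree greater than $i$ vanish in the quotient, so the inclusion of $K$ into $Y_k$ is a chain map. It is not nullhomotopic, since neither the differential nor the ideal can contribute the identity of $K$.

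Write $K=M_1M_2^\vee$ for $(k,j)$--tangles $M_1$ and $M_2$. Bending $M_2^\vee$ to the other side and applying \eqref{slide} gives
\begin{equation}\label{bend}
\Hom(K,Y_k)\cong\Hom(M_1,Y_kM_2)\simeq\Hom(M_1,M_2Y_j).
\end{equation}
The $j$--cable of a positive curl is regularly isotopic to a full twist, which has $j(j-1)$ crossings, with one curl on each arc. Only the identity resolution of the full twist survives in the quotient, and each curl shifts degree by $-\frac12$. So the cabled curl becomes the identity tangle in degree $-j^2/2$. The circle $x$ adds $2j$ crossings. Hence
\[
i\le-|m|j^2/2+\epsilon j.
\]
The right side is $0$ for $j=0$ and at most $-2$ for $j\ge2$. Now take $j_0=0$ and $j_0=2$.
\end{proof}

A crossingless matching $M$ of $k$ points, crossed with the attaching circle, gives $k/2$ disjoint annuli bounded by the cable. Creating these, with at most one dot on each, is a cobordism from $r$ to $D_k$. For $D_k^x$, first create $x$ by a dotted or undotted birth and then create the annuli. The images of $1\in W(r)$ under these cobordisms will be called {\em standard classes}. They have homological degree 0.

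We can {\em absorb} $x$ into a neighboring strand by attaching the untwisted band for which the band sum is the strand on the other side of the attaching solid torus. This is a cobordism $b$ from $D_k^x$ to the diagram $D_k$ of a new lift. When $k=0$, the birth of $x$ followed by $b$ is isotopic in $T\times I\times[0,1]$ to the trace of a vertical motion of the strand.

To include the case $N=0$ in parts (a) and (b) below, define $W(a)$ in that case to be $\Hom(\emptyset,a)$ in the cobordism category of $\A$.

\begin{lem}\label{psi}
There are linear maps $\psi\colon HW(D_k)\to\F$, for all lifts and all even $k$, with the following properties.
\begin{itemize}
\item[(a)] The standard classes span $H^0W(D_k)$. The value of $\psi$ on a standard class is 1 if every annulus is dotted and 0 otherwise, and $\psi=0$ in nonzero homological degrees.
\item[(b)] The value of $\psi$ is unchanged by braiding the cable in the attaching solid torus, and by creating a dotted annulus between two new adjacent components. It becomes 0 after creating an undotted annulus.
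\item[(c)] If $|m|\ge2$, the composite $\psi\circ W(b)\colon HW(D_k^x)\to\F$ is the same for every absorption $b$, whichever strand is used and whether it lies over or under the handle.
\end{itemize}
\end{lem}

\begin{proof}
Replace $Y_k$ by the complex of Lemma~\ref{top}, with terms $Y^i$, and filter by $i$. Write $D(K)$ for the diagram with a crossingless tangle $K$ in the box. By Lemma~\ref{row} the spectral sequence has one row. (For $N=0$ there are no other crossings.) Thus the homology in degree 0 is the cokernel of
\[
HW(D(Y^{-1}))\to HW(D(Y^0)).
\]

Let $K=M_1M_2^\vee$ have through-degree 0. Retracting the circles of $D(K)$ off the strands identifies $HW(D(K))$ with the Khovanov homology of the planar closure of $K$, which is $\Hom(M_2,M_1)$. Also, \eqref{bend} with $j=0$ gives
\begin{equation}\label{hom}
H^0\Hom(K,Y_k)\cong\Hom(M_1,M_2)\otimes V^{\otimes\epsilon}.
\end{equation}
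Both identifications are natural in $K$, since neck cutting writes any morphism between such tangles as a sum of products of morphisms of the two factors.

Every element of $HW(D(K))$ is the image of $\id_{M_2}\in HW(D(M_2M_2^\vee))$ under a morphism $M_2M_2^\vee\to K$. The element $\id_{M_2}$ is given by the births of $k/2$ circles. When $K$ is a term of $Y^0$, compose with its inclusion to get a chain map $M_2M_2^\vee\to Y_k$. By \eqref{hom}, this is homotopic to a sum of dotted versions of one cobordism. That cobordism creates $x$ if $\epsilon=1$, slides the arcs of $M_2$ through the box, and joins them to those of $M_2^\vee$ by saddles. With the births, it forms the annuli of the matching $M_2$. Hence standard classes span the homology in degree 0, for both $D_k$ and $D_k^x$.

For $\epsilon=0$, the right side of \eqref{hom} is $\Hom(K,1_k)$, where $1_k$ is the identity tangle. Let $\pi\colon Y^0\to1_k$ correspond to the inclusion $Y^0\to Y_k$. By naturality, $\pi$ vanishes on the image of $Y^{-1}$. Define $\psi$ on the cokernel by taking the planar closure of $\pi$ and capping the resulting $k$ circles with undotted disks. By naturality again, a standard class is sent to $k/2$ spheres carrying the dots of the annuli. This proves (a).

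Creating an annulus preserves homological degree and takes standard classes to standard classes. This gives the assertions about annuli in (b). For braids, we first show that all fully dotted standard classes agree. Any two matchings are connected by saddles, so suppose $M_1$ and $M_2$ differ by one. Running the movie $M_1\to M_2\to M_1$ around the attaching circle gives the annuli of $M_1$ with two of them tubed together. The same surface is obtained by tubing two annuli of $M_2$. Dot each of its components. Cutting the two tubes in turn shows that its class equals the fully dotted class of each matching. By (a), this class spans the part of $H^0W(D_k)$ of lowest quantum degree, and $\psi$ is the projection onto it. A braid induces a homogeneous automorphism of the finite dimensional space $HW(D_k)$. It therefore preserves both gradings, and acts trivially on this copy of $\F$.

For (c), apply $b$ to a standard class. The band is disjoint from the attaching solid torus, so it can be attached before the annuli are created. It then cancels the birth of $x$. If the birth was undotted, we get the corresponding standard class of the new lift. If it was dotted, we get 0, since the dot lies on a strand. In particular the homogeneous map $W(b)$ has homological degree 0. Thus $\psi\circ W(b)$ is supported in degree 0, where its values on a spanning set do not depend on $b$.
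\end{proof}

When $N=0$, we still need a map $e\colon H\B(D_k)\to E\otimes HW(D_k)$. By Lemma~\ref{top}, only trivial circles occur in $\A$ in degrees $0$ and $-1$. Hence the gluing map $\B(\gamma)\otimes W(D_k)\to\B(D_k)$ is an isomorphism on $H^0$. Define $e$ on $H^0$ by its inverse followed by the map of Lemma~\ref{essential}, and set $e=0$ in other degrees. This commutes with the braid and annulus maps.

Now let $S\subset C$ be a properly embedded surface bounded by a lift of $\gamma$. After an isotopy, it meets the handle in $k$ parallel copies of the core. Let $S^\circ=S\cap(P\times I)$, and define
\[
\iota(S)=(\id_E\otimes\psi)\,e[S^\circ]\in E
\]
if $k$ is even, and $\iota(S)=0$ if $k$ is odd.

\begin{prop}\label{invariant}
The element $\iota(S)$ depends only on the smooth isotopy class of $S$ in $C$ rel boundary. If $S$ is a flat surface in $P\times I$ whose projection $F$ is essential, then $\iota(S)=F$.
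\end{prop}

\begin{proof}
As in \cite{MN}, follow the intersections with the cocore during a generic isotopy. They move in the cocore disk, and are created or canceled in pairs. Thus $S^\circ$ changes by isotopies rel boundary, by braiding the cable, and by the following move and its inverse: create an annulus between two new adjacent cable components, and tube it to $S^\circ$. The parity of $k$ is preserved. The first two changes preserve $\iota$ by Proposition~\ref{class} and Lemma~\ref{psi}(b). For the third, cut the tube. By Lemma~\ref{psi}(b), the term with a dot on the annulus has the original value, and the other term has value 0. The last assertion is the case $k=0$.
\end{proof}

\section{Obstructing extensions}\label{Obstruct}

\begin{proof}[Proof of Theorem~\ref{rigid}]
For an essential surface $F$ with boundary $\gamma$, let $F^+$ be obtained from
\[
(F\times\{1\})\cup(\gamma\times[\tfrac12,1])\subset\partial C
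\]
by pushing its interior into a collar of $\partial C$. Define $F^-$ similarly from the bottom, with boundary $\gamma\times\{-\frac12\}$. Both are isotopic rel boundary to flat copies of $F$, so $\iota(F^\pm)=F$. This proves (a).

For (b), let $\Phi$ be a diffeomorphism of $C$ extending $\hat g$. We may assume it is $\hat g\times\id$ on the collar. Then $\Phi$ fixes $F^+$ and sends $F^-$ to $g(F)^-$. If $N=0$, the annuli $\gamma\times I$ miss the handle, so we can extend both $F^\pm$ to have boundary $\gamma\times\{0\}$. They are then isotopic rel boundary, hence so are their images under $\Phi$. Applying $\iota$ gives $F=g(F)$ in $E$.

Now suppose $N>0$. Choose $N$ meridians $x_1,\dots,x_N$ of the attaching solid torus, one beside each strand. They bound disks $\Delta$, obtained by pushing their meridional disks in $T\times I$ into the interior of $P\times I$. We arrange that $\Delta$ is a product in the collar. Let $G=\Phi(\Delta)$. This is another family of disks, and it agrees with $\Delta$ in the collar.

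Let $\beta$ be any sequence of absorptions of all the $x_i$, performed in the outermost part of the collar. It lies over the part of $\partial C$ where $\hat g$ is the identity, so
\[
\Phi\bigl(\beta\circ(F^+\cup\Delta)\bigr)=\beta\circ(F^+\cup G).
\]
Each band cancels a disk of $\Delta$, so $\beta\circ(F^+\cup\Delta)$ is isotopic to a flat copy of $F$. Let $\beta_-$ absorb one meridian into each strand, so that every strand ends under the handle. Then $\beta_-\circ(F^+\cup\Delta)$ is isotopic to $F^-$. Applying $\Phi$, we find
\begin{equation}\label{down}
\iota\bigl(\beta_-\circ(F^+\cup G)\bigr)=g(F).
\end{equation}
This holds for every $m\ne0$, and $F$ need not be connected.

Assume $|m|\ge2$. Replacing $F$ by two parallel copies, we may assume $N$ is even. This does not affect the conclusion, since the copies are distinguished by their boundaries. Group the strands into adjacent pairs, and place two meridians between the strands of each pair. Let $\beta_+$ absorb both meridians into the first strand of their pair. That strand goes under the handle and comes back over it, so $\beta_+\circ(F^+\cup\Delta)$ is isotopic to $F^+$. Applying $\Phi$ gives
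\begin{equation}\label{back}
\iota\bigl(\beta_+\circ(F^+\cup G)\bigr)=F.
\end{equation}
In particular $G$ meets the handle in an even number of cores.

The left sides of \eqref{down} and \eqref{back} are obtained by applying $\id_E\otimes(\psi\circ W(\beta_\mp))$ to the same class $e[F^+\cup G^\circ]$. We claim that $\psi\circ W(\beta_-)=\psi\circ W(\beta_+)$. Change $\beta_-$ to $\beta_+$ one pair of strands at a time. The moves for different pairs have disjoint supports, so we can perform those of the pair being changed last. The two sequences then differ only in their final absorption, at which point a single meridian remains. Lemma~\ref{psi}(c) shows that they give the same functional. Hence $g(F)=F$ in $E$.
\end{proof}

For $|m|=1$, we show instead that the disks $G$ have the same effect on essential surfaces of different slopes. The first step is to show that a surface lying under $F$ can be replaced, to leading order, by its cycle of flat surfaces. Similar filtration arguments appear in \cite{QW} and \cite{MWW}.

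\begin{lem}\label{leading}
Let $S\subset P\times I$ be a surface with boundary diagram $L$, whose cycle $(S_s)$ has homological degree $d$. Let $F$ be a flat surface lying over $S$. Filter the complex of $\partial F\cup L$ by the homological degree of the crossings of $L$. Then $[F\cup S]$ is represented by a cycle of total degree $d$ and filtration at least $d$, whose leading term is
\[
\bigl([F\cup S_s]\bigr)_s\in\bigoplus_sH\B(\partial F\cup L_s).
\]
Here each surface occurring in $S_s$ is placed flat under $F$.
\end{lem}

\begin{proof}
Put $F$ in general position, and filter the complex of each frame of the movie of $F\cup S$ by the crossings of $S$ with itself. There are three kinds of events.

An event of $S$ alone takes place in a disk missing $F$. Its map is homogeneous for the filtration. The components are the flat cobordisms used to construct $(S_s)$, extended by the identity.

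A Morse move of $F$, or a second Reidemeister move between $F$ and $S$, acts separately on each resolution of $S$ by the map of that same move.

Finally, a strand of $F$ may pass over a crossing of $S$. Before and after, the local complex is the cone on the saddle between the two smoothings of that crossing. Moving the strand over the two smoothings gives homotopy equivalences that commute with the saddle up to homotopy. They are therefore the diagonal entries of a filtered equivalence of the cones. This is homotopic to the map of the third Reidemeister move, because the complex of a braid has only one self-equivalence of degree 0 over $\F$, up to homotopy \cite[Section~8.3]{BN}.

The leading term of the composite is the composite of the leading terms, and this computes $[F\cup S_s]$. Only events of the first kind change the homological degree.
\end{proof}

Let $N>0$. Orient the components of $\gamma$ in parallel, so that their total class $v\in H_1(T)$ has $\mu\cdot v=N$. We may take $\gamma$ invariant under translation by $\mu/N$. Attaching the trace of this translation defines an automorphism $\tau$ of $E$, whose direction we choose so that $g_\mu=\tau^N$. Translations along $\gamma$ act trivially, so
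\begin{equation}\label{tau}
g_t=\tau^{\,t\cdot v}\quad\text{on }E.
\end{equation}

\begin{lem}\label{universal}
Let $\kappa$ be prime, and let $G\subset C(\kappa,m)$ be a surface bounded by $x_1,\dots,x_N$ that is a product in the collar. There are coefficients $c_{a,Z}\in\F$, almost all zero, such that for every essential surface $F$ with $N$ strands, of any slope,
\[
\iota\bigl(\beta_-\circ(F^+\cup G)\bigr)\equiv\sum_{a,Z}c_{a,Z}\,\tau^a\,e[F\cup Z]
\]
modulo surfaces with Euler characteristic less than $\chi(F)$. Here $a\in\Z$, and $Z$ runs over isotopy classes of possibly empty unions of disjoint, nonperipheral incompressible tori, placed flat under $F$.
\end{lem}

\begin{proof}
We may assume $G$ meets the handle in an even number of cores. Let $L\subset\A$ be the boundary diagram of $G^\circ$, and let $(G_s)$ be its cycle. The surface $F^+$ lies over $G^\circ$, so Lemma~\ref{leading} applies. By Lemma~\ref{row}, the corresponding spectral sequence for $W(r\cup L)$ has the single row $\bigoplus_sHW(r\cup L_s)$. Thus $HW(r\cup L)$ is the homology of this row, and our class is determined by its leading term. Extend the functional $\psi\circ W(\beta_-)$ from the cycles of the row to a linear functional $\Theta$ on the whole row. Then
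\[
\iota\bigl(\beta_-\circ(F^+\cup G)\bigr)=\sum_s(\id_E\otimes\Theta)\,e[F\cup G_s],
\]
and neither $\Theta$ nor $G_s$ depends on $F$.

By Proposition~\ref{class}, $[F\cup G_s]$ depends only on the element $G_s\in\B(L_s)$. Using the skein relations, write $G_s$ as a sum of surfaces $S$ followed by dotted or undotted births in $\A$. We can arrange that each $S$ is bounded by parallel copies of $\mu$, and that its components are incompressible and not spheres. The births act only on the factor $W$. It therefore suffices to show that
\begin{equation}\label{form}
e[F\cup S]\equiv\sum_{a,Z}\tau^ae[F\cup Z]\otimes w_{a,Z},
\end{equation}
with $w_{a,Z}\in HW(r\cup\partial S)$ independent of $F$.

No component of $S$ is a disk, projective plane or Klein bottle. None is a M\"obius band, since $\mu\ne0$ in $H_1(P;\F)$. So $S$ has negative degree unless it is an undotted union of annuli and tori. The movie of two flat surfaces has no first Reidemeister moves, so $[F\cup S]$ has quantum degree $\chi(F)+\deg S$. By Lemma~\ref{row}, $HW(r\cup\partial S)$ lies in quantum degree 0. Thus $e[F\cup S]\equiv0$ when $\deg S<0$.

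In the remaining case, the annuli are boundary parallel because $\kappa$ is prime. Hence $S=Z\sqcup S'$, where $Z$ is as in the statement, and $S'$ lies in the collar of $T$ and is the product of $\mu$ with a 1--manifold in $\lambda\times[0,1]$. The part of the movie outside the collar gives $[F\cup Z]$. The surface $S'$ is a composite of moves of two kinds. One kind creates or cancels two adjacent circles in $\A$. It acts only on $W$, by a map independent of $F$ (Lemma~\ref{local}).

The other kind slides an outermost circle out of $\A$, along $\gamma$, and back in at the opposite side. As in Lemma~\ref{row}, a straight resolution is a sequence of signs with sum 0. Each sign records whether the corresponding circle shifts the strands by $\mu/N$ or $-\mu/N$. The slide permutes these signs cyclically, and takes nonstraight resolutions to nonstraight ones. Moving one such shift once around $T$ and then straightening in $\A$ translates $\gamma$ by $\pm\mu/N$. Thus the slide also acts on $E$ by $\tau^{\pm1}$. The exponent depends only on the sign of the moving circle and the direction of the slide, and not on the slope of $\gamma$. This proves \eqref{form}.
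\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
As recalled in the introduction, the listed twists extend. Conversely, let $\Phi$ be a smooth extension of $f_t$.

If $|m|\ge2$, Theorem~\ref{rigid}(b) and Lemma~\ref{spin} show that $t$ is a multiple of the slope of every strict surface. By Lemma~\ref{slopes}, $t\in\Z(pq\mu+\lambda)$ for a torus knot, and $t=0$ for every other knot.

Now let $|m|=1$, and let $\kappa$ be a nontorus knot. We must show that $t\in\Z\mu$. If some strict surface has slope $\mu$, this again follows from Theorem~\ref{rigid}(b) and Lemma~\ref{spin}. Otherwise $\kappa$ is prime, and the surfaces $F$ and $F'$ of Lemma~\ref{slopes} both cross $\mu$. Replace them by unions of parallel copies so that they have the same number $N$ of strands. Their boundary classes then satisfy $\mu\cdot v=\mu\cdot v'=N$, so $v-v'$ is a nonzero multiple of $\mu$.

Use the same disks $\Delta$ and $G=\Phi(\Delta)$ for both surfaces. Each $Z$ can be isotoped off $F$, so $e[F\cup Z]$ is the essential surface $F\sqcup Z$. By Lemma~\ref{spin} applied to multiples of $\mu$, the orbits of $F$ and $F'$ under $\tau$ are infinite. The surfaces $\tau^a(F\sqcup Z)$ are therefore distinct basis elements of $E$, all with Euler characteristic $\chi(F)$. By \eqref{down}, \eqref{tau} and Lemma~\ref{universal},
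\[
\tau^{\,t\cdot v}F=\sum_{a,Z}c_{a,Z}\,\tau^a(F\sqcup Z).
\]
Hence the only nonzero coefficient has $a=t\cdot v$ and $Z=\emptyset$. The same three statements applied to $F'$ now give $\tau^{\,t\cdot v'}F'=\tau^{\,t\cdot v}F'$. It follows that $t\cdot(v-v')=0$, so $t\in\Z\mu$.
\end{proof}

\begin{Remarks}
(a) The hypothesis $|m|\ge2$ enters the argument only through the inequality $-|m|j^2/2+j\le-2$ in Lemma~\ref{top}. This fails for $|m|=1$ and $j=2$. Some step had to fail there, since Gompf extended the meridian twist for $|m|=1$.

(b) The introduction of \cite{DMZ} quotes the result of Ray and Ruberman on torus knots for all $m\ne0$. Gompf \cite{G1}, \cite{G2} states it for $|m|=1$, and Theorem~\ref{main} shows that this restriction is necessary.

(c) Since $g_t\times\id_I$ extends over the handle, twisting by $t$ at the top and by $t'$ at the bottom extends exactly when $t'-t\in\E(\kappa,m)$. Thus Theorem~\ref{main} also decides the extension problem for twists on both tori $T\times\{\pm1\}$, which are not parallel in $\partial C(\kappa,m)$ when $|m|\ge2$.

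(d) Gompf's original corks have a further property: their longitudinal twists produce infinitely many smoothings of one closed, simply connected 4--manifold. Our argument takes place inside $C(\kappa,m)$ and does not provide such embeddings.
\end{Remarks}

\begin{ques}
For a nontorus knot $\kappa$ and $|m|\ge2$, does $C(\kappa,m)$ embed in a closed, simply connected 4--manifold so that the twists $f_t$, $t\in\Z\oplus\Z$, give pairwise nondiffeomorphic manifolds?
\end{ques}

\begin{thebibliography}{MMMM}

\bibitem[A]{A} S.~Akbulut, {\em A fake compact contractible 4--manifold}, J. Differential Geom. 33 (1991).

\bibitem[AAPY]{AAPY} S.~Akbulut, A.~Akhmedov, B.~D.~Park and E.~Z.~Y{\i}ld{\i}z, {\em Homotopy four-spheres I. Stein splittings and torus surgeries}, arXiv:2612.37055.

\bibitem[AF]{AF} M.~Asaeda and C.~Frohman, {\em A note on the Bar-Natan skein module}, Internat. J. Math. 18 (2007).

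\bibitem[APS]{APS} M.~Asaeda, J.~Przytycki and A.~Sikora, {\em Categorification of the Kauffman bracket skein module of $I$--bundles over surfaces}, Algebr. Geom. Topol. 4 (2004).

\bibitem[AKMR]{AKMR} D.~Auckly, H.~J.~Kim, P.~Melvin and D.~Ruberman, {\em Equivariant corks}, Algebr. Geom. Topol. 17 (2017).

\bibitem[BN]{BN} D.~Bar-Natan, {\em Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem[CGLS]{CGLS} M.~Culler, C.~Gordon, J.~Luecke and P.~Shalen, {\em Dehn surgery on knots}, Ann. of Math. 125 (1987).

\bibitem[CS]{CS} M.~Culler and P.~Shalen, {\em Varieties of group representations and splittings of 3--manifolds}, Ann. of Math. 117 (1983).

\bibitem[CFHS]{CFHS} C.~Curtis, M.~Freedman, W.-C.~Hsiang and R.~Stong, {\em A decomposition theorem for h--cobordant smooth simply-connected compact 4--manifolds}, Invent. Math. 123 (1996).

\bibitem[DMZ]{DMZ} I.~Dai, A.~Mallick and I.~Zemke, {\em Gompf's cork and Heegaard Floer homology}, arXiv:2312.08258.

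\bibitem[F]{F} M.~Freedman, {\em The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

\bibitem[G1]{G1} R.~Gompf, {\em Infinite order corks}, Geom. Topol. 21 (2017); arXiv:1603.05090.

\bibitem[G2]{G2} R.~Gompf, {\em Infinite order corks via handle diagrams}, Algebr. Geom. Topol. 17 (2017); arXiv:1607.04354.

\bibitem[K]{K} U.~Kaiser, {\em Bar-Natan theory and tunneling between incompressible surfaces in 3--manifolds}, arXiv:2211.01937.

\bibitem[MN]{MN} C.~Manolescu and I.~Neithalath, {\em Skein lasagna modules for 2--handlebodies}, J. Reine Angew. Math. 788 (2022).

\bibitem[Ma]{Ma} R.~Matveyev, {\em A decomposition of smooth simply-connected h--cobordant 4--manifolds}, J. Differential Geom. 44 (1996).

\bibitem[MWW]{MWW} S.~Morrison, K.~Walker and P.~Wedrich, {\em Invariants of 4--manifolds from Khovanov--Rozansky link homology}, Geom. Topol. 26 (2022).

\bibitem[N]{N} G.~Nahm, {\em Khovanov homology can distinguish exotic Mazur manifolds}, preprint.

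\bibitem[NZ]{NZ} W.~Neumann and D.~Zagier, {\em Volumes of hyperbolic three-manifolds}, Topology 24 (1985).

\bibitem[QW]{QW} H.~Queffelec and P.~Wedrich, {\em Khovanov homology and categorification of skein modules}, Quantum Topol. 12 (2021).

\bibitem[RR]{RR} A.~Ray and D.~Ruberman, {\em Four-dimensional analogues of Dehn's lemma}, J. London Math. Soc. 96 (2017).

\bibitem[RW]{RW} Q.~Ren and M.~Willis, {\em Khovanov homology and exotic 4--manifolds}, arXiv:2402.10452.

\bibitem[Ro]{Ro} L.~Rozansky, {\em A categorification of the stable $SU(2)$ Witten--Reshetikhin--Turaev invariant of links in $S^2\times S^1$}, arXiv:1011.1958.

\bibitem[Te]{Te} Y.~Teng, {\em Infinite order corks that admit Stein structures}, arXiv:2608.17462.

\end{thebibliography}
\end{document}
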